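\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\newcommand{\rn}{\mathbb R^n}
\newcommand{\om}{\omega}
\newcommand{\omr}{\omega_{p(r)}}
\newcommand{\oms}{\omega_p^*}
\newcommand{\wh}{\widehat}
\newcommand{\lng}{\langle}
\newcommand{\rng}{\rangle}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[A maximal dyadic sum operator and monotonicity]
{The weak $L^2$ estimate for the maximal dyadic sum operator on
$\mathbb R^n$ by monotonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Pramanik and Terwilleger proved a weak type $(2,2)$ estimate for a discrete
model of the Carleson--Sj\"olin operator on $\mathbb R^n$. We give a short
proof that uses no trees, no stopping times and no theory of singular
integrals. Each tile is charged to the increments of two bounded quantities
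that are monotone in the scale, and the sum over the tiles telescopes.
\end{abstract}

\maketitle

\section{Introduction}

Carleson's theorem \cite{carleson} of 1966 asserts that the Fourier series of
a square integrable function converges almost everywhere. Sj\"olin
\cite{sjolin} extended the underlying maximal inequality to
Calder\'on--Zygmund operators on $\rn$. The later proofs of Carleson's theorem
by C.~Fefferman \cite{fefferman} and by Lacey and Thiele \cite{lt} cut the
operator into pieces indexed by tiles, and then gather the tiles into trees.
Pramanik and Terwilleger \cite{pt} carried the method of \cite{lt} to $\rn$.
Their main theorem is a weak $L^2$ estimate for a maximal dyadic sum operator.
It rests on a selection of trees by mass, another by energy, and an estimate
for a single tree.

The simplest earlier proof of Carleson's theorem that we know is the recent one
of Fragkos and Krause \cite{fk}. It treats the Hilbert kernel on the line, and
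it gives weak $L^p$ bounds for all $1<p<\infty$, which we do not pursue. At
each of a sequence of levels it selects tops greedily and counts them by a
$TT^*$ argument. For each top it then runs an iterated stopping time in two
dyadic grids. It also calls on the $L^2$ and BMO bounds for the maximally
truncated Hilbert transform, and on the inequalities of John--Nirenberg and
Fefferman--Stein.

In this paper we prove the theorem of \cite{pt}, in every dimension, without
selecting, ordering or grouping the tiles. Apart from calculus and Plancherel's
theorem, we use only Jensen's inequality and the Hardy--Littlewood maximal
theorem. The main idea is to \emph{add} the Gaussian spectrogram of $f$ to a
smoothed copy of the graph of the linearizing function $N$. A convex functional
of this sum is monotone in the scale. Its rate of change controls a variance,
which is small near a tile only if $f$ and $N$ have one common frequency there.
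A second monotone quantity captures the cancellation of the dual function.

Several ingredients are borrowed. The linearization, the dual form and the
density of a tile come from \cite{fefferman,lt,pt}, and the two cases in our
Lemma \ref{lem3} correspond to the two kinds of trees in \cite{lt}. Lemma
\ref{lem1} is an instance of the heat flow method \cite{bct,bb}. Convex
functionals of the spectrogram, at a fixed scale, were studied by Lieb
\cite{lieb} and Carlen \cite{carlen}. For a single frequency, Lemma \ref{lem2}
is a form of the classical convexity proof of the Littlewood--Paley inequality
\cite[Chapter IV]{stein}. Both lemmas can be read as Bellman function
arguments, which Kova\v c \cite{kovac} applied to a Walsh form related to
Carleson's theorem. Di Plinio \cite{diplinio} uses convexity, through
Clarkson's inequality, to count tiles within a proof by trees. We have not seen
the two monotone quantities below in the literature.

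Section 2 fixes the notation, states the theorem and linearizes it. Section 3
states three lemmas and deduces the theorem from them. They are proved in
Sections 4, 5 and 6. The last section recovers the estimates of Carleson and
Sj\"olin.

\section{Main Theorem}

Let $n\ge1$. A \emph{tile} is a product $p=I_p\times\om_p$ of half-open dyadic
cubes in $\rn$ with $|I_p||\om_p|=1$. We write $s_p$ for the side of $I_p$,
$c(I)$ for the center of a cube $I$, and $\om_{p(1)},\dots,\om_{p(2^n)}$ for
the dyadic children of $\om_p$ in lexicographical order. Put
$\wh f(\eta)=\int f(x)e^{-2\pi ix\cdot\eta}\,dx$ and $D=\nabla_x/(2\pi i)$, so
that $\sigma(D)$ is the Fourier multiplier with symbol $\sigma$.

Fix a nonzero Schwartz function $\phi$ such that $\wh\phi$ is real and
supported in $[-\frac1{10},\frac1{10}]^n$. Fix also
$m\in C^\infty(\rn\setminus\{0\})$, homogeneous of degree $0$, and
$r\in\{2,\dots,2^n\}$. Define
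\begin{gather*}
\phi_p(x)=|I_p|^{-1/2}e^{2\pi ic(\om_{p(1)})\cdot x}
\phi\Bigl(\frac{x-c(I_p)}{s_p}\Bigr),\qquad
\psi_p^\zeta=m(D-\zeta)\phi_p,\\
B^r_\zeta f=\sum_p\lng f,\phi_p\rng\,\psi_p^\zeta\,1_{\omr}(\zeta).
\end{gather*}
All constants, including those in $\lesssim$ and $\approx$, depend only on $n$
and on the fixed functions $\phi$ and $m$.

\begin{theorem}[Pramanik and Terwilleger]\label{thm}
For all $f\in L^2(\rn)$,
\begin{equation}\label{weak}
\Bigl\|\sup_{\zeta\in\rn}|B^r_\zeta f|\Bigr\|_{L^{2,\infty}(\rn)}
\le C\|f\|_{L^2(\rn)}.
\end{equation}
The same bound holds when the sum is restricted to any set of tiles.
\end{theorem}

We use the Poisson kernel $P_s(x)=c_ns(s^2+|x|^2)^{-(n+1)/2}$ and the Gaussian
$\gamma_t$. These are the probability densities with
$\wh{P_s}(\eta)=e^{-2\pi s|\eta|}$ and $\wh{\gamma_t}(\eta)=e^{-t|\eta|^2/4}$.
We have $P_s*P_s=P_{2s}\approx P_s$, and
\begin{equation}\label{harnack}
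P_s(x-y)\lesssim(1+|y|/s)^{n+1}P_s(x).
\end{equation}
It follows that $P_s*\gamma_t\approx P_s$ for $s^2\le t\le8s^2$, and that the
convolution of $P_s$ with a nonnegative function has comparable values
throughout any cube of side $s$.

Let $p$ be a tile and $s=s_p$. Call a symbol $\sigma$ \emph{tame} if
$|\partial^\alpha\sigma|\le C_\alpha s^{|\alpha|}$ on the support of
$\wh{\phi_p}$, for all $\alpha$. Products of tame symbols are tame. Rescaling
and integration by parts show that, for tame $\sigma$,
\begin{equation}\label{tame}
|I_p|^{-1/2}|\sigma(D)\phi_p(y)|\lesssim(1+|x-y|/s)^{-n-1}P_s(x-y),
\qquad x\in I_p,\ y\in\rn.
\end{equation}
The support of $\wh{\phi_p}$ is at distance at least $3/(20s)$ from $\omr$. Let
$\oms$ be the convex set of points within distance $1/(10s)$ of $\omr$. For
$\zeta\in\oms$ we have $|\eta-\zeta|\approx1/s$ on that support. Hence, for
$\zeta\in\oms$, $\xi\in\om_p$ and $s^2\le t\le4s^2$, the following symbols in
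$\eta$ are uniformly tame:
\[
m(\eta-\zeta),\quad \frac{\partial_jm(\eta-\zeta)}{s},\quad
\frac{\eta_j-\zeta_j}{s|\eta-\zeta|^2},\quad e^{2\pi s|\eta-\zeta|},\quad
e^{t|\eta-\xi|^2/2}.
\]

For Schwartz $f$ the series $B^r_\zeta f(x)$ converges absolutely, since by
\eqref{tame} the tiles of scale $s$ contribute at most a constant times the
integral of $|\wh f|$ over an annulus $|\eta-\zeta|\approx1/s$. It is enough to
prove \eqref{weak} for Schwartz $f$ and finite sets of tiles, with a uniform
constant. Fatou's lemma then gives the full sum, and the operator extends to
$L^2$ by continuity. (One may equally extend the finite sums to $L^2$ first,
and then pass to any pointwise limit of them.)

A finite sum is continuous in $\zeta$ on each cube of a fine dyadic grid, so
the supremum may be taken over rational $\zeta$. By monotone convergence, it
suffices to estimate $Bf(x)=B^r_{N(x)}f(x)$ uniformly over measurable
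$N:\rn\to\rn$ with finite range. By the maximal theorem, the set
\[
\Omega=\Bigl\{\sup_{s>0}P_s*|f|^2>1\Bigr\}
\]
has measure $\lesssim\|f\|_2^2$. Let $E\subset\rn\setminus\Omega$ be bounded
and of positive measure, and let $g$ be measurable with $|g|\le1$. Put
$E_p=E\cap N^{-1}(\omr)$ and
\[
a_p=|I_p|^{-1/2}|\lng f,\phi_p\rng|,\qquad
b_p=|I_p|^{-1/2}\Bigl|\int_{E_p}g(y)\,\overline{\psi_p^{N(y)}(y)}\,dy\Bigr|.
\]
We shall prove that
\begin{equation}\label{goal}
\sum_p|I_p|\,a_pb_p\le C_0\bigl(\|f\|_2^2+|E|\bigr).
\end{equation}
This implies the theorem. Indeed, let $E$ be a bounded subset of
$\{|Bf|>2C_0\}\setminus\Omega$, and let $g=Bf/|Bf|$ on $E$. The left side of
\eqref{goal} is at least $\int_E|Bf|\ge2C_0|E|$, so $|E|\le\|f\|_2^2$. Thus
$|\{|Bf|>2C_0\}|\lesssim\|f\|_2^2$, and \eqref{weak} follows by homogeneity.

From now on $f$, $N$, $E$ and $g$ are fixed, and we discard the tiles with
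$|E_p|=0$.

\section{Main Argument}

For $\xi\in\rn$ and $t>0$ consider the following functions of $x$:
\[
F=e^{-t|D-\xi|^2/2}f,\qquad \rho=1_E\,e^{-t|N-\xi|^2}.
\]
They are the parts of $f$ and of $E$ that have frequency near $\xi$. For $s>0$
and $\zeta\in\rn$ put
\begin{align*}
U&=P_s*\bigl(|F|^2+\gamma_t*\rho\bigr),\\
Q(\zeta)&=P_s*\bigl(|(D-\zeta)F|^2+\gamma_t*(|N-\zeta|^2\rho)\bigr),
\qquad G=\min_{\zeta\in\rn}Q(\zeta).
\end{align*}
All convolutions are in $x$, and $U>0$ and $G\ge0$ are functions of
$(x,\xi,t,s)$. One should think of $U$ as a density and of $G/U$ as the
variance of its frequency. We also need the weight
\[
W(u)=u^{1/2}(1+u)^{-1/2-\delta}\approx\min(u^{1/2},u^{-\delta}),
\qquad \delta=\frac1{2n+2}.
\]
Finally, to a tile $p$ we attach the numbers
\[
\mu_p=P_{s_p}*1_{E_p}(c(I_p)),\qquad
\beta_p=\sup_{\zeta\in\oms}|I_p|^{-1/2}|\lng g1_{E_p},\psi_p^\zeta\rng|.
\]

\begin{lemma}\label{lem1}
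We have
\[
\sum_{s\in2^{\mathbb Z}}s^n\int_{s^2}^{4s^2}\!\!\iint W(U)\,G\,dx\,d\xi\,dt
\lesssim\|f\|_2^2+|E|.
\]
\end{lemma}

\begin{lemma}\label{lem2}
We have
\[
\sum_p|I_p|\,\beta_p^2\,\mu_p^{-1/2}\lesssim|E|.
\]
\end{lemma}

\begin{lemma}[The Tile Inequality]\label{lem3}
Let $p$ be a tile and $s=s_p$. At every point $(x,\xi,t)$ of the box
$I_p\times\om_p\times[s^2,4s^2]$,
\[
a_pb_p\lesssim s^2\,W(U)\,G+\beta_p^2\,\mu_p^{-1/2}.
\]
\end{lemma}

Average the last inequality over the box, which has measure $3s^2$, and
multiply by $|I_p|=s^n$. The boxes of a given scale are disjoint. Summing over
$p$ and applying Lemmas \ref{lem1} and \ref{lem2}, we obtain \eqref{goal}, and
with it Theorem \ref{thm}.

\section{Proof of Lemma 1}

Put $h(u)=\int_0^uW(v)\,dv/v$ and $\Psi(u)=uh(u)$. The functions $h$ and $W$
are bounded, and $|uW'|\le W/2$. Hence
\[
\Psi'=h+W,\qquad \Psi''=\frac Wu+W'\ge\frac W{2u}.
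\]
The monotone quantity is
\[
H(s,t)=t^{n/2}\iint\Psi(U)\,dx\,d\xi.
\]
By Plancherel's theorem $t^{n/2}\iint U=\pi^{n/2}(\|f\|_2^2+|E|)$, so
$0\le H\lesssim\|f\|_2^2+|E|$. Doubling $s$ replaces $U$ by $P_s*U$, so
$H(2s,t)\le H(s,t)$ by Jensen's inequality. We claim that
\begin{equation}\label{mono}
-\partial_tH\ge\frac12\,t^{n/2}\iint W(U)\,G\,dx\,d\xi.
\end{equation}
Given this, the term with index $s$ in Lemma \ref{lem1} is at most
$2H(s,s^2)-2H(2s,4s^2)$, and the sum telescopes.

To prove \eqref{mono}, write $L=D-\xi$ and $\kappa=1/(16\pi^2)$. On the Fourier
side one sees that
\[
\partial_tF=-\tfrac12L^2F,\qquad\nabla_\xi F=tLF,\qquad
\Delta_\xi F=t^2L^2F-ntF,
\]
where $L^2=\sum_jL_j^2$. With $R=\operatorname{Re}(\overline FL^2F)$, the
product rule gives
\begin{gather*}
\partial_t|F|^2=-R,\qquad 2\kappa\Delta_x|F|^2=|LF|^2-R,\\
\Delta_\xi|F|^2=2t^2\bigl(|LF|^2+R\bigr)-2nt|F|^2.
\end{gather*}
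For the other part of $U$ we have
\[
\partial_t\gamma_t=\kappa\Delta\gamma_t,\qquad
\partial_t\rho=-|N-\xi|^2\rho,\qquad
\Delta_\xi\rho=4t^2|N-\xi|^2\rho-2nt\rho.
\]
Set $A=P_s*|F|^2$, $J=\nabla_\xi U/(2t)$ and $V=Q(\xi)-\kappa\Delta_xA$.
Eliminating $R$ and adding the two parts, we get
\begin{equation}\label{pde}
\partial_tU=\kappa\Delta_xU-V,\qquad\dv_\xi J=2tV-nU.
\end{equation}
Moreover
$J=P_s*\bigl(\operatorname{Re}(\overline FLF)+\gamma_t*((N-\xi)\rho)\bigr)$.
Therefore $Q(\zeta)=Q(\xi)-2(\zeta-\xi)\cdot J+|\zeta-\xi|^2U$, and
\begin{equation}\label{var}
G=Q(\xi)-|J|^2/U.
\end{equation}
Now differentiate $H$, use \eqref{pde}, integrate by parts and use \eqref{var}.
With $h$, $W$, $\Psi$ and their derivatives evaluated at $U$, this gives
\begin{align*}
-t^{-n/2}\partial_tH
&=\iint\Bigl(-\frac n{2t}hU+(h+W)V-\kappa\Psi'\Delta_xU\Bigr)\\
&=\iint\Bigl(\frac h{2t}\dv_\xi J+WQ(\xi)-\kappa W\Delta_xA
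-\kappa\Psi'\Delta_xU\Bigr)\\
&=\iint\Bigl(WG+\kappa W'\,\nabla_xU\cdot\nabla_xA
+\kappa\Psi''|\nabla_xU|^2\Bigr).
\end{align*}
These steps are legitimate. Since $f$ is Schwartz and $E$ and $N$ are bounded,
$|F|^2$ and $\gamma_t*\rho$ are Schwartz in $(x,\xi)$, locally uniformly in
$t$, and so are their $t$-derivatives. Also $|J|^2/U\le Q(\xi)$ and
$|\nabla_xU|+|\nabla_xA|\lesssim U/s$. So all the terms and vector fields
involved are integrable.

For every $\zeta\in\rn$ we have
$\nabla_x|F|^2=-4\pi\operatorname{Im}(\overline F(D-\zeta)F)$. By the
Cauchy--Schwarz inequality, $\kappa|\nabla_xA|^2\le UQ(\zeta)$, and so
$\kappa|\nabla_xA|^2\le UG$. With $X=(\kappa|\nabla_xU|^2/U)^{1/2}$, the last
integrand is therefore at least
\[
W\bigl(G-\tfrac12XG^{1/2}+\tfrac12X^2\bigr)\ge\tfrac12WG.
\]
This proves \eqref{mono}. \qed

\section{Proof of Lemma 2}

For a dyadic cube $\om$ and $v\in\rn$ put $E_\om=E\cap N^{-1}(\om)$ and
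\[
u_{\om,v}(y)=1_{E_\om}(y)\bigl(e^{-2\pi iv\cdot y}g(y),\,3\bigr)
\in\mathbb C\times\mathbb R=\mathbb R^3.
\]
The monotone quantity is now
\[
\Sigma(s)=\sum_{|\om|=s^{-n}}\int\Phi_{\om,s}\,dx,\qquad\text{where}\quad
\Phi_{\om,s}(x)=\max_{v\in\overline\om}|P_s*u_{\om,v}(x)|^{3/2}
\]
and $s\in2^{\mathbb Z}$. Since
$|P_s*u_{\om,v}|\le\sqrt{10}\,P_s*1_{E_\om}\le\sqrt{10}$, we have
$0\le\Sigma(s)\lesssim|E|$. We pass from the scale $2s$ to the scale $s$ in two
steps.

\emph{Merging the cubes.} If $\om_1,\dots,\om_{2^n}$ are the children of $\om$,
then
\begin{equation}\label{merge}
\sum_i\Phi_{\om_i,s}\le\Phi_{\om,s}.
\end{equation}
To see this, fix $x$ and put $\lambda_i=\Phi_{\om_i,s}(x)^{2/3}$ and
$\nu_i=P_s*1_{E_{\om_i}}(x)$, so that $\lambda_i\le\sqrt{10}\,\nu_i$. Let
$\lambda_j$ be the largest of the $\lambda_i$, which we may assume positive,
and let it be attained at $v\in\overline{\om_j}$. The vectors
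$z_i=P_s*u_{\om_i,v}(x)$ satisfy $|z_j|=\lambda_j$ and
$z_i\cdot z_j\ge9\nu_i\nu_j-\nu_i\nu_j\ge\frac45\lambda_i\lambda_j$. Projecting
their sum on $z_j$, we find
\[
\Phi_{\om,s}(x)\ge\Bigl|\sum_iz_i\Bigr|^{3/2}
\ge\Bigl(\lambda_j+\frac45\sum_{i\ne j}\lambda_i\Bigr)^{3/2}
\ge\lambda_j^{3/2}+\frac65\lambda_j^{1/2}\sum_{i\ne j}\lambda_i
\ge\sum_i\lambda_i^{3/2}.
\]

\emph{Refining the kernel.} For each $\om$, the function
$\Gamma_{\om,s}=P_s*\Phi_{\om,s}-\Phi_{\om,2s}$ is nonnegative by Jensen's
inequality. We claim that, if $s_p=s$ and $\om=\omr$, then
\begin{equation}\label{gain}
\beta_p^2\,\mu_p^{-1/2}\lesssim\Gamma_{\om,s}(x),\qquad x\in I_p.
\end{equation}
Fix $x$, and let $\Phi_{\om,2s}(x)$ be attained at $v\in\overline\om$. Put
$Y=P_s*u_{\om,v}$ and $z=P_s*Y(x)$. Then $|Y|^{3/2}\le\Phi_{\om,s}$ and
$|z|^{3/2}=\Phi_{\om,2s}(x)$. On the half-space where the last coordinate is
positive, the Hessian of $|y|^{3/2}$ is at least $\frac34|y|^{-1/2}$ times the
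identity. Expand this function about $z$ and average. The linear term has mean
zero, so
\[
\Gamma_{\om,s}(x)\ge\frac38\,P_s*\frac{|Y-z|^2}{(|Y|+|z|)^{1/2}}(x).
\]
Also $P_s*(|Y|+|z|)^{1/2}(x)\lesssim(P_{2s}*1_{E_p}(x))^{1/2}
\lesssim\mu_p^{1/2}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{osc}
\bigl(P_s*|Y-z|(x)\bigr)^2\lesssim\mu_p^{1/2}\,\Gamma_{\om,s}(x).
\end{equation}
Let $Y_1$ and $z'$ be the complex components of $Y$ and $z$. For $\zeta\in\oms$
put $\varphi=e^{2\pi s|D-v|}\psi_p^\zeta$. Since
$e^{2\pi iv\cdot y}Y_1=e^{-2\pi s|D-v|}(g1_{E_p})$ and $\wh\varphi(v)=0$,
\[
\lng g1_{E_p},\psi_p^\zeta\rng
=\int\bigl(Y_1(y)-z'\bigr)e^{2\pi iv\cdot y}\,\overline{\varphi(y)}\,dy.
\]
As $v\in\oms$, the bound \eqref{tame} applies to $\varphi$ and gives
$\beta_p\lesssim P_s*|Y-z|(x)$. Together with \eqref{osc}, this proves
\eqref{gain}.

Integrate \eqref{gain} over $I_p$, sum over the tiles of scale $s$, and use
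\eqref{merge}:
\[
\sum_{s_p=s}|I_p|\,\beta_p^2\,\mu_p^{-1/2}
\lesssim\sum_{|\om|=(2s)^{-n}}\int\bigl(\Phi_{\om,s}-\Phi_{\om,2s}\bigr)\,dx
\le\Sigma(s)-\Sigma(2s).
\]
The sum over $s$ telescopes. \qed

\section{Proof of Lemma 3: The Tile Inequality}

Fix $(x,\xi,t)$ in the box, and choose $\zeta$ with $Q(\zeta)=G$. Since
$\rho\gtrsim1_{E_p}$ and $P_s*\gamma_t\approx P_s$, we have
\begin{equation}\label{lower}
\mu_p\approx P_s*1_{E_p}(x)\lesssim U,\qquad
P_s*\bigl(1_{E_p}|N-\zeta|^2\bigr)(x)\lesssim G.
\end{equation}
Also $\lng f,\phi_p\rng=\lng F,e^{t|D-\xi|^2/2}\phi_p\rng$, so \eqref{tame}
gives $a_p\lesssim P_s*|F|(x)\le U^{1/2}$.

We first compare these quantities with the weight. Let
$d=1+\operatorname{dist}(x,E)/s$. The function $F$ is the convolution of $f$
with a modulation of $\gamma_{2t}$, so $|F|^2\le\gamma_{2t}*|f|^2$. Since
$P_s*|f|^2\le1$ on $E$, it follows from \eqref{harnack} that
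\[
U\lesssim P_s*|f|^2(x)+1\lesssim d^{n+1}.
\]
The tail of $P_s$ gives $\mu_p\lesssim1/d$, and \eqref{tame} gives
$b_p\lesssim d^{-n-1}\mu_p$. Hence $\mu_p^{1/2}$ is at most a constant times
each of $U^{1/2}$ and $U^{-\delta}$, while
$a_p\lesssim U^{1/2}\le(1+U)W(U)\lesssim d^{n+1}W(U)$. Therefore
\begin{equation}\label{weight}
\mu_p^{1/2}\lesssim W(U),\qquad a_pb_p\lesssim W(U)\,\mu_p.
\end{equation}

\emph{Case 1: $\zeta\notin\oms$.} Then $|N-\zeta|\ge1/(10s)$ on $E_p$, so
$\mu_p\lesssim s^2G$ by \eqref{lower}. By \eqref{weight},
$a_pb_p\lesssim s^2W(U)G$.

\emph{Case 2: $\zeta\in\oms$.} Then we can write
\[
\lng f,\phi_p\rng=\sum_{j=1}^n\Bigl\lng(D_j-\zeta_j)F,\
\frac{D_j-\zeta_j}{|D-\zeta|^2}\,e^{t|D-\xi|^2/2}\phi_p\Bigr\rng,
\]
and \eqref{tame} gives
$a_p\lesssim s\,P_s*|(D-\zeta)F|(x)\le sG^{1/2}$. For $y\in E_p$, the segment
from $\zeta$ to $N(y)$ lies in $\oms$. Integrating the derivative of
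$\psi_p^\zeta$ along it and using \eqref{tame}, we get
\[
|I_p|^{-1/2}\bigl|\psi_p^{N(y)}(y)-\psi_p^\zeta(y)\bigr|
\lesssim s\,|N(y)-\zeta|\,P_s(x-y).
\]
By \eqref{lower} and the Cauchy--Schwarz inequality,
$b_p\lesssim\beta_p+s(\mu_pG)^{1/2}$. Thus
\[
a_pb_p\lesssim sG^{1/2}\beta_p+\mu_p^{1/2}s^2G
\lesssim\beta_p^2\,\mu_p^{-1/2}+\mu_p^{1/2}s^2G,
\]
and \eqref{weight} completes the proof. \qed

\section{An Application}

The proof of Theorem \ref{thm} is complete. For the reader's convenience we
recall how the averaging argument of \cite{lt,pt} yields the following
estimate. When $n=1$ and $m=1_{(-\infty,0)}$, it is the weak $L^2$ bound for
Carleson's operator.

\begin{theorem}[Carleson, Sj\"olin]
Let $m\in C^\infty(\rn\setminus\{0\})$ be homogeneous of degree $0$. For every
Schwartz function $f$,
\[
\Bigl\|\sup_{\zeta\in\rn}|m(D-\zeta)f|\Bigr\|_{L^{2,\infty}}\le C\|f\|_{L^2}.
\]
\end{theorem}

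\begin{proof}
Let $\om$ be a dyadic cube of side $1/s$, with children $\om_{(i)}$. Expansion
in Fourier series on $\om$ gives
\[
\sum_{\om_p=\om}\lng f,\phi_p\rng\wh{\phi_p}(\eta)
=\wh f(\eta)\,\wh\phi\bigl(s(\eta-c(\om_{(1)}))\bigr)^2.
\]
So the part of $B^r_\zeta$ with $2^{-K}\le s_p\le2^K$ is the Fourier multiplier
with symbol
\[
m(\eta-\zeta)\sum_{2^{-K}\le s\le2^K}\ \sum_{|\om|=s^{-n}}
1_{\om_{(r)}}(\zeta)\,\wh\phi\bigl(s(\eta-c(\om_{(1)}))\bigr)^2.
\]
The maximal bound of Theorem \ref{thm} persists when the frequency grid is
translated or dilated. It also persists under averaging, since $L^{2,\infty}$
is normable. Averaging over the translations in a common period turns the inner
sum into $\Theta(s(\eta-\zeta))$, where
\[
\Theta(\eta)=\int_{q_{(r)}}\wh\phi\bigl(\eta+u-c(q_{(1)})\bigr)^2\,du,
\qquad q=[0,1)^n.
\]
This function is smooth, nonnegative, nonzero and compactly supported away from
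the origin. Next average over the dilations by $2^\lambda$, $0\le\lambda\le1$,
and let $K\to\infty$. By dominated convergence and Fatou's lemma, the theorem
holds for the symbol $m\theta$, where
$\theta(\eta)=\int_0^\infty\Theta(s\eta)\,ds/s$.

The function $\theta$ is smooth away from the origin, homogeneous of degree
$0$, and positive on an open cone. Hence finitely many of its images $\theta_j$
under orthogonal maps have a positive sum on $\rn\setminus\{0\}$. After an
orthogonal change of variables, each term of
$m=\sum_j\theta_j\cdot\bigl(m/\sum_i\theta_i\bigr)$ is of the kind just
treated.
\end{proof}

\end{document}
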